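# Pseudoholomorphic curves for self-dual harmonic 2-forms without a Seiberg–Witten hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taubes proved that the zero circles of a transversely vanishing self-dual harmonic 2-form bound a pseudoholomorphic curve, provided the 4-manifold has a non-zero Seiberg–Witten invariant. We obtain the same conclusion on every closed 4-manifold with $b^+\ge1$, under an explicit open and dense condition on the metric. The curves exist in all large classes near the ray of the form, and they equidistribute. Without the condition, the zero set still bounds with multiplicity at most two. For symplectic forms we obtain exactly holomorphic Donaldson divisors for a fixed generic almost complex structure.

## 1. Introduction

Let $(X,g)$ be a closed, connected, oriented Riemannian 4-manifold with $b^+\geq 1$. Let $\mathcal H^+$ be the space of self-dual harmonic 2-forms, with inner product $\xi\cdot\eta=\int\xi\wedge\eta$ and unit sphere $\Sigma$. A form $\omega\in\Sigma$ with zero set $Z=Z_\omega$ defines an almost complex structure $J$ on $X\setminus Z$, with canonical bundle $K$.

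**Definition.** An *$\omega$-curve* is a locally finite sum $T=\sum m_aC_a$ of irreducible $J$-holomorphic subvarieties of $X\setminus Z$, with positive integer multiplicities and finite energy $\mathcal E(T)=\sum m_a\int_{C_a}\omega$. It is an *$(\omega,\mathfrak s)$-curve*, for a spin$^c$ structure $\mathfrak s$ on $X$, if it is Poincaré dual to $\frac12(c_1(\mathfrak s)+c_1(K))\in H^2(X\setminus Z;\mathbb R)$.

If $\omega$ vanishes transversely, then $Z$ is a union of circles and $K$ has degree 2 on their linking spheres [T, Lemma 2.1]. An $(\omega,\mathfrak s)$-curve then has intersection number 1 with each linking sphere.

### Previous results

Taubes [T, Theorems 1.2 and 2.3] proved that an $(\omega,\mathfrak s)$-curve exists if the Seiberg–Witten invariant of $\mathfrak s$ is non-zero. For transverse $\omega$ it suffices that the equations perturbed by $r\omega$ be solvable for unbounded $r$ [T, Theorem 2.2]. Gerig [G] defined curve counts for near-symplectic forms and identified them with the Seiberg–Witten invariants modulo 2.

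For $b^+=1$, wall-crossing supplies non-zero invariants [OT]. Its family version [LL] gives solutions for *some* member of a sphere of perturbations. For $b^+>1$ all the invariants may vanish, as for $\#m\,\mathbb{CP}^2$ and $\#m\,(S^2\times S^2)$ with $m\ge2$.

The constructions of Donaldson [D] and Auroux–Donaldson–Katzarkov [ADK] need no invariants. They give symplectic surfaces that need not be holomorphic for a prescribed $J$. Jabuka [Ja] gave examples of curves for generic $J$ in classes with zero invariant, where $J$ is chosen after the surface.

### New results

Say that spin$^c$ structures $\mathfrak s_k$ are *asymptotic to* $\omega_0\in\Sigma$ if $c_1(\mathfrak s_k)/2\lambda_k\to[\omega_0]$ for some $\lambda_k\to\infty$. Such sequences always exist, because the classes $c_1(\mathfrak s)$ form a coset of a full lattice in $H^2(X;\mathbb R)$. Consider the condition

$$(*)\qquad\text{no non-zero }\eta\in\mathcal H^+\text{ is pointwise orthogonal to }\omega_0 .$$

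**Theorem A.** *Let $\omega_0\in\Sigma$ vanish transversely, with $Z$ possibly empty, and satisfy $(*)$. If $\mathfrak s_k$ is asymptotic to $\omega_0$, then an $(\omega_0,\mathfrak s_k)$-curve $T_k$ exists for every large $k$. It has finite area and, as a current on $X$, has boundary $Z$ (suitably oriented). The curves can be chosen so that $T_k/\lambda_k\to\omega_0$ as currents on $X$.*

*Conversely, if $\omega_0$ vanishes transversely and such curves exist for every asymptotic sequence and all large $k$, then $(*)$ holds.*

Condition $(*)$ places no restriction on the manifold or on the form.

**Proposition B.** *Condition $(*)$ holds for a $C^\infty$-open and dense subset of the metrics for which $\omega_0$ is self-dual.*

The next two theorems do not assume $(*)$.

**Theorem C.** *If $\omega_0\in\Sigma$ vanishes transversely, there is an $\omega_0$-curve of finite area with boundary $Z$ or $2Z$.*

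**Theorem D.** *Let $\omega_0\in\Sigma$ be arbitrary, and let $\mathfrak s_k$ be asymptotic to it. For large $k$ there are $\omega_k\in\Sigma$ and $(\omega_k,\mathfrak s_k)$-curves $T_k$ such that $\omega_k\to\omega_0$ and the measures $\lambda_k^{-1}\omega_k|_{T_k}$ converge to $\omega_0\wedge\omega_0$.*

So for every metric, curves exist for a dense set of harmonic forms. Applying Theorem A to twists of the canonical spin$^c$ structure of a symplectic manifold gives the following.

**Corollary E.** *Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $[\omega]$ integral. Let $J$ be a compatible almost complex structure with no non-zero closed $J$-anti-invariant 2-form. Then for all large $k$ the real class $k[\omega]$ is dual to a closed $J$-holomorphic curve $T_k$, and $T_k/k\to\omega$.*

Such $J$ are open and dense, by [TWZ] or Proposition B. As in [T], our curves may be singular or have multiple components. I do not know whether the alternative $2Z$ in Theorem C is ever needed.

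### Method

We treat the perturbing form as an unknown. The Borsuk–Ulam theorem then gives Seiberg–Witten solutions, for some $\omega\in\Sigma$, that satisfy almost $\lambda^2/2$ point constraints. A curve through that many well-placed points has large area, while its energy is bounded by about $\lambda\,\omega_0\cdot\omega$. This forces $\omega$ to be near $\omega_0$. Under $(*)$, a distribution of points that depends suitably on $\omega$ forces $\omega=\omega_0$.

The first step is a form of family wall-crossing [LL], proved by finite-dimensional approximation as in [BF]. The area bound is modelled on the ball-packing argument for the ECH Weyl law [CHR, H]. Irie [I] used that law to prove equidistribution; see [Be, Sh] for recent related Weyl laws.

## 2. Conventions and quoted results

Normalize the pointwise inner product on 2-forms by $\xi\wedge*\eta=2\langle\xi,\eta\rangle\,dv$. Thus $|e^{12}+e^{34}|=1$, and the norm of a self-dual form is its comass. Write $w=|\omega|$ and $\hat\omega=\omega/w$, so that $2\int w^2dv=1$ for $\omega\in\Sigma$.

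A 2-current $T=\vec T\|T\|$ of locally finite mass on $X\setminus Z$ is *$\omega$-positive* if $\hat\omega(\vec T)=1$ almost everywhere. By Wirtinger's inequality $\vec T$ is then a convex combination of complex lines, so
$$\eta(\vec T)=\langle\eta,\hat\omega\rangle\quad\text{for self-dual }\eta. \tag{1}$$
Its energy is $\mathcal E(T)=\int w\,d\|T\|$. Since $\int\varphi\,d\|T\|=T(\varphi\hat\omega)$, positivity passes to weak limits and the mass measures converge. This remains true when $\omega$ varies along the sequence.

For a section $u$ of a Hermitian line bundle with connection $\nabla$ of curvature $-iF$, put
$$h=1-|u|^2,\qquad j=\operatorname{Re}\langle\nabla u,iu\rangle,\qquad \Psi(v,v')=2\operatorname{Re}\langle i\nabla_vu,\nabla_{v'}u\rangle,$$
$$\mathcal J=\Psi+hF=F+dj .$$

We use the following results.

**(R1)** [PPS, Theorem 1.2(i)]. On a closed oriented Riemannian manifold, let smooth pairs $(u_n,\nabla_n)$ have $|u_n|\le1$ and bounded $\int(|\nabla u|^2+r_n^{-1}|F|^2+r_nh^2)$, where $r_n\to\infty$. Then a subsequence of $\mathcal J_n/2\pi$ converges to an integral cycle of codimension two.

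**(R2)** [RT; DSS]. An $\omega$-positive, locally integral cycle is, away from a discrete set, a smooth $J$-holomorphic surface with locally constant multiplicity. It is therefore a sum of subvarieties in the sense of [T, §2d].

**(R3)** [IL, §4]. On a Euclidean ball there is a linear operator $P$, an average of the radial homotopy operators, with $dP+Pd=1$ on forms of positive degree. It is bounded on $C^0$, on $L^1$, and from $L^2$ to $W^{1,2}$.

**(R4)** [Ki; St]. A positive, locally integral 2-cycle in $\mathbb C^2$ with mass at most $m\pi s^2$ in every ball $B_s(0)$ is supported on an algebraic curve of degree at most $m$.

**(R5)** (Aronszajn's unique continuation theorem, and [Bä].) A non-zero $\eta\in\mathcal H^+$ vanishes to finite order at each point. Its zero set has finite 2-dimensional Hausdorff measure.

## 3. From solutions to curves

Fix $\mathfrak s$, with spinor bundles $W^\pm$. Write spin$^c$ connections as $A=A_0-ia$. Let $G_A=G_{A_0}+da$ be $i/2$ times the curvature of $\det W^+$; it represents $\pi c_1(\mathfrak s)$.

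For self-dual $\eta$, let $\gamma(\eta)=\frac i2\sum_{l<m}\eta_{lm}e_le_m$ act on $W^+$. Its eigenvalues are $\pm|\eta|$. Define the self-dual form $q(\psi)$ by $q(\psi)(e_l,e_m)=\langle ie_le_m\psi,\psi\rangle$ for $l\ne m$. Then
$$\langle\gamma(\eta)\psi,\psi\rangle=\langle\eta,q(\psi)\rangle,\qquad \gamma(q(\psi))\psi=|\psi|^2\psi,\qquad |q(\psi)|=|\psi|^2 .$$
Up to normalization, Taubes's equations are
$$D_A\psi=0,\qquad G_A^+=r(\omega-q(\psi)). \tag{2}$$

On $X\setminus Z$ let $E_\omega\subset W^+$ be the positive eigenline of $\gamma(\omega)$. It satisfies $2c_1(E_\omega)=c_1(\mathfrak s)+c_1(K)$. Write $\psi=\alpha+\beta$ with $\alpha=\sqrt w\,u\in E_\omega$ and $\beta\perp E_\omega$. Let $\nabla$ be the projection of $A$ to $E_\omega$.

We use the following substitute for evaluation at a point. Let $U$ be a small geodesic ball with centre $x$ and $\overline U\cap Z=\emptyset$. Trivialize $E_\omega|_U$ by radial parallel transport for the projection of $A_0$, and write $\nabla=d-ib$. Set
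$$\ell_U(\omega,a,\psi)=\int_Ue^{-iPb}u\,dv\ \in\ E_\omega|_x\subset W_x^+ .$$
This is linear in $\psi$. It is jointly continuous when $a$ and $\psi$ carry the $C^0$ topology.

The next proposition extends the existence part of [T, Theorem 2.2] to varying forms with arbitrary zero sets.

**Proposition 1.** *Let $(A_n,\psi_n)$ solve (2) with $r_n\to\infty$ and $\omega_n\to\omega$ in $\Sigma$. After passing to a subsequence, there is an $(\omega,\mathfrak s)$-curve $T$ with*
$$\mathcal E(T)\le\tfrac12c_1(\mathfrak s)\cdot\omega-\frac1{8\pi}\int R_g\,w\,dv, \tag{3}$$
*where $R_g$ is the scalar curvature. If $\overline U\cap Z_\omega=\emptyset$ and $\ell_U(\omega_n,a_n,\psi_n)=0$ for all large $n$, then $\operatorname{spt}T$ meets $\overline U$.*

*Proof.* We mostly suppress $n$. Local estimates are on compact subsets of the complement of the limiting zero set, and are uniform for large $n$.

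*Step 1: global bounds.* The Weitzenböck formula $D_A^*D_A=\nabla_A^*\nabla_A-2\gamma(G_A^+)+R_g/4$ gives
$$\nabla_A^*\nabla_A\psi+2r(|\psi|^2-\gamma(\omega))\psi+\tfrac14R_g\psi=0. \tag{4}$$
By the maximum principle, $\sup|\psi|^2\le\sup w+C/r$. Pairing the formula with $\psi$ and using $q(\psi)=\omega-G_A^+/r$ gives
$$\int\Big(|\nabla_A\psi|^2+\frac2r|G_A^+|^2\Big)=\pi c_1(\mathfrak s)\cdot\omega_n-\frac14\int R_g|\psi|^2 . \tag{5}$$
Also $2\int(|G_A^+|^2-|G_A^-|^2)=\pi^2c_1(\mathfrak s)^2$. Hence $\nabla_A\psi$ and $r^{-1/2}G_A$ are bounded in $L^2(X)$, and $|\psi|^2\to w$ in $L^2(X)$.

*Step 2: local bounds.* Project (4) to $E_\omega^\perp$. The covariant derivatives of the projection do not depend on $a$, so
$$\nabla_A^*\nabla_A\beta+2r(|\psi|^2+w)\beta$$
is bounded in $L^2_{\rm loc}$. Pairing with $\chi^2\beta$, for a cutoff function $\chi$, gives
$$\|\chi\nabla_A\beta\|_2^2+cr\|\chi\beta\|_2^2\le C\|\chi\beta\|_2 .$$
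Thus $r\beta$ is bounded and $\nabla_A\beta\to0$ in $L^2_{\rm loc}$.

The form $F-G_A$ is independent of $a$, and $|q(\psi)-|u|^2\omega|\le C|\beta|$. Therefore
$$F^+=rh\,\omega+O_{L^2_{\rm loc}}(1),\qquad G_A^+=rh\,\omega+O_{L^2_{\rm loc}}(1). \tag{6}$$
It follows that $|\nabla u|^2+r^{-1}|F|^2+rh^2$ is bounded in $L^1_{\rm loc}$, and hence so is $\mathcal J$.

Next we claim that every section $u$ of $E_\omega$ satisfies
$$D_A(\sqrt w\,u)=\sqrt w\sum_l e_l\nabla_lu .$$
The difference of the two sides is tensorial in $u$. So it suffices to check the claim at a point $p$, for a unit section with $\nabla u(p)=0$. Differentiating the definition of $q$ gives
$$d^*q(\alpha)(v)=2\operatorname{Re}\langle i(v\cdot D_A\alpha+\nabla_{A,v}\alpha),\alpha\rangle .$$
For $\alpha=\sqrt w\,u$ we have $q(\alpha)=\omega$, so the left side is zero. The term containing $\nabla_{A,v}\alpha$ vanishes at $p$. The vectors $v\cdot\alpha$ fill $W^-_p$, so $D_A\alpha(p)=0$, which proves the claim.

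For our solutions $D_A\alpha=-D_A\beta\to0$ in $L^2_{\rm loc}$. Hence
$$|\nabla u|^2-2\langle\Psi,\hat\omega\rangle=\Big|\sum_le_l\nabla_lu\Big|^2\to0\quad\text{in }L^1_{\rm loc}. \tag{7}$$

*Step 3: the limit is integral.* Pass to a subsequence such that, on $X\setminus Z_\omega$,
$$\mathcal J/2\pi\rightharpoonup T,\qquad(|\nabla u|^2+2rwh^2)\,dv\rightharpoonup\mu .$$
Since $\mathcal J=F+dj$, the current $T$ is closed and represents $c_1(E_\omega)$.

We apply (R1) on a closed coordinate cube $[-1,1]^4$. First replace $u$ by $\theta(|u|)u/|u|$, where $\theta$ is smooth with values in $[0,1]$, $\theta(s)=s$ near $0$, and $\theta(s)=1$ for $s\ge1$. This preserves the energy bound. It changes $j$ by $O(|h||\nabla u|)$, which tends to $0$ in $L^1$, so it does not change $T$.

Now take the tent map $\mathbb R/4\mathbb Z\to[-1,1]$ that is the identity on $[-1,1]$. Round its corners on intervals of length $\delta_n$, keeping it 1-Lipschitz. Pull the $n$-th pair back to the 4-torus by the product of four such maps. Each pair is smooth, so the energies stay bounded if $\delta_n\to0$ fast enough. By (R1), $T$ is integral inside the cube.

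*Step 4: the limit is positive.* Every unit self-dual $\eta$ satisfies $2\langle\Psi,\eta\rangle\le|\nabla u|^2$. With (6), this gives $2\pi T(\eta)\le\int|\eta|\,d\mu$ for self-dual test forms. A unit simple 2-vector pairs to 1 with some unit self-dual form. As $T$ is rectifiable, it follows that $2\pi\|T\|\le\mu$.

On the other hand, (6) and (7) give $2\pi T(\varphi\hat\omega)=\int\varphi\,d\mu$. Hence $T$ is $\omega$-positive and $\mu=2\pi\|T\|$.

We have $|\nabla_A\alpha|^2\ge w|\nabla u|^2-\frac12g(dw,dh)$, and the last term tends weakly to zero. By (6), $\frac2r|G_A^+|^2-2rw^2h^2\to0$ in $L^1_{\rm loc}$. So the limit of the left side of (5) is at least $\int w\,d\mu=2\pi\mathcal E(T)$. This proves (3). By (R2), $T$ is an $(\omega,\mathfrak s)$-curve.

*Step 5: the constraint.* Suppose $\operatorname{spt}T$ misses $\overline U$. Then $\mu(\overline U)=0$. So on $U$ the quantities $\nabla u$, $j$ and $r^{1/2}h$ tend to $0$ in $L^2$, and $\mathcal J\to0$ in $L^1$. By (R3),
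$$b-dPb=PF=P\mathcal J-j+dPj\to0\quad\text{in }L^1(U).$$
The functions $\tilde u=e^{-iPb}u$ are uniformly bounded. They therefore satisfy $d\tilde u\to0$ and $|\tilde u|\to1$ in $L^1(U)$. The Poincaré inequality gives $|\ell_U|\to\operatorname{vol}U\ne0$. ∎

## 4. Solutions with many constraints

The complex index of the Dirac operator is $\operatorname{ind}\mathfrak s=(c_1(\mathfrak s)^2-\operatorname{sign}X)/8$.

**Lemma 2.** *Let $0\le N<\operatorname{ind}\mathfrak s$. Let $L:\Sigma\times C^0(T^*X)\times C^0(W^+)\to\mathbb C^N$ be continuous, and linear in the last variable. For every $r_0>0$ there are $r>r_0$, $\omega\in\Sigma$ and a smooth solution of (2) with $L(\omega,a,\psi)=0$.*

*Proof.* The Sobolev space $H^3$ is closed under products and embeds in $C^0$. For $\phi\in H^3(W^+)$, Hodge theory gives a unique coexact $a(\phi)\in H^4$ and a unique $\eta(\phi)\in\mathcal H^+$ with
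$$G_{A_0}^++d^+a=\eta-q(\phi).$$
Both are continuous and even in $\phi$, and bounded on bounded sets. Put $\tilde L(\phi)=\|\eta\|\,L(\eta/\|\eta\|,a,\phi)$, with value $0$ when $\eta=0$. This map is continuous and odd.

Let $V_m^\pm$ be the span of the eigenspinors of $D_{A_0}^2$ in $W^\pm$ with eigenvalue at most $m$, and let $\Pi_m$ be the spectral projection. Then $\dim_{\mathbb C} V_m^+-\dim_{\mathbb C} V_m^-=\operatorname{ind}\mathfrak s>N$. Fix $R>0$. By the Borsuk–Ulam theorem, the odd map
$$\phi\mapsto\big(D_{A_0}\phi-\Pi_m(ia(\phi)\cdot\phi),\ \tilde L(\phi)\big)\in V_m^-\oplus\mathbb C^N$$
has a zero $\phi_m\in V_m^+$ with $\|\phi_m\|_{H^3}=R$.

The $\Pi_m$ are uniformly bounded on $H^3$, so the $\phi_m$ are bounded in $H^4$. A subsequence converges in $H^3$ to some $\phi$ with
$$\|\phi\|_{H^3}=R,\qquad D_A\phi=0,\qquad G_A^+=\eta-q(\phi),\qquad\tilde L(\phi)=0 .$$
Elliptic regularity makes $a$ and $\phi$ smooth.

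Suppose $\|\eta\|\le r_0$. The maximum principle gives $\sup|\phi|^2\le\sup|\eta|+C$. Elliptic estimates for $d^*+d^+$ and $D_{A_0}$ then bound $(a,\phi)$ in $W^{1,p}$ for all finite $p$, and inductively in $H^3$. These bounds do not depend on $R$. So for large $R$ we must have $r:=\|\eta\|>r_0$. Take $\omega=\eta/r$ and $\psi=\phi/\sqrt r$. ∎

## 5. Lower bounds for area

**Lemma 3.** *For $0<\delta<1$ there is $\rho_\delta>0$ with the following property. Given a geodesic ball $B=B_\rho(x)$ with $\rho\le\rho_\delta$ and an integer $M$, there are balls $U_1,\dots,U_M\Subset B$ such that*
$$\|T\|(B)\ge(1-\delta)(\sqrt{2n}-2)\pi\rho^2$$
*whenever $\omega\in\Sigma$, $w\ge\delta$ on $B$, $n\le M$, and $T$ is an $\omega$-curve meeting $\overline U_1,\dots,\overline U_n$.*

*Proof.* Where $w\ge\delta$, the form $d\hat\omega$ is bounded in terms of $\delta$. The standard monotonicity formula says that $e^{C_\delta s}s^{-2}\|T\|(B_s(y))$ is non-decreasing for small balls inside $B$. It is at least $\pi$ if $y\in\operatorname{spt}T$. Choose $\rho_\delta$ small, with $e^{C_\delta\rho_\delta}\le1+\delta$.

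The positively oriented orthogonal complex structures $I$ on $T_xX$ form a 2-sphere. For each $I$, the complex polynomials of degree less than $m$ form a space of dimension $D=m(m+1)/2$. So the pairs consisting of $I$ and such a non-zero polynomial up to scale have real dimension $2D$.

The $(D+1)$-tuples of points on which one of these polynomials vanishes thus form a semialgebraic set of dimension at most $2D+2(D+1)<4(D+1)$. Choose $p_1,\dots,p_M\in T_xX$ so that $(p_1,\dots,p_{D+1})$ avoids this set for every $m\geq1$ with $D<M$. Let $U_l$ be the ball of radius $\epsilon^2$ about $\exp_x(\epsilon p_l)$.

Fix $1\le n\le M$, and let $m\geq0$ be maximal with $m(m+1)/2<n$. Then $m\ge\sqrt{2n}-2$. It suffices to show that for all small $\epsilon$, every $(\omega,T)$ as in the statement has $\|T\|(B)\ge(1-\delta)m\pi\rho^2$.

Otherwise take counterexamples with $\epsilon\to0$ and convergent forms, and dilate normal coordinates by $1/\epsilon$. By monotonicity and Federer–Fleming compactness, a subsequence converges to a locally integral cycle in $T_xX$ that is positive for some $I$. Its mass in $B_s(0)$ is at most $(1-\delta^2)m\pi s^2$. By the lower density bound, its support contains $p_1,\dots,p_n$. By (R4) these points lie on a curve of degree less than $m$, contrary to their choice. ∎

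Let $\mathcal F=\{f\in L^2(X):f\ge0,\ 2\int f^2\le1\}$ with the weak topology. It is compact and metrizable.

**Proposition 4.** *For every $\varepsilon>0$ there is $\lambda_0$ with the following property. Suppose $c_1(\mathfrak s)^2=4\lambda^2$ with $\lambda\ge\lambda_0$, and let $\Phi_n:\Sigma\to\mathcal F$ be any sequence of continuous maps. Then along a subsequence there are $\omega_n\to\omega$ in $\Sigma$ with $\Phi_n(\omega_n)\to f$, and there is an $(\omega,\mathfrak s)$-curve $T$ satisfying (3) and*
$$\frac1\lambda\int\varphi w\,d\|T\|\ \ge\ 2\int\varphi wf\,dv-\varepsilon \tag{8}$$
*for all 1-Lipschitz $\varphi:X\to[0,1]$.*

*Proof.* Fix a small $\delta$. By Vitali's theorem, choose finitely many disjoint balls $B_i=B_{\rho_i}(x_i)$ that cover all of $X$ except volume $\delta$. We require that:

- $\rho_i\le\min(\delta,\rho_\delta)$;
- $2(1-\delta)\operatorname{vol}B_i\le\pi^2\rho_i^4$;
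- $w$ oscillates by at most $\delta$ on $B_i$, for every $\omega\in\Sigma$.

These balls do not depend on $\lambda$. Lemma 3 with $M=\lceil\lambda^2\rceil$ gives balls $U_{il}\subset B_i$, with centres $x_{il}$.

Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $0$ below $2\delta$ and to $1$ above $3\delta$. Define
$$\nu_i(\omega,f)=(1-\delta)\lambda^2\chi(w(x_i))\frac{(\int_{B_i}f)^2}{\operatorname{vol}B_i}.$$
This is continuous on $\Sigma\times\mathcal F$. By Cauchy–Schwarz, $\sum_i\nu_i\le(1-\delta)\lambda^2/2$. Consider the continuous map
$$\Lambda_n(\omega,a,\psi)=\Big(\big(\nu_i(\omega,\Phi_n(\omega))-l\big)_+\ \ell_{U_{il}}(\omega,a,\psi)\Big)_{i,l}\in\bigoplus_{i,l}W^+_{x_{il}} .$$
An entry is understood to be zero when its coefficient is zero.

At most $(1-\delta)\lambda^2/2$ entries are non-zero, and each of these lies in the line $E_\omega|_{x_{il}}$. Letting $\omega$ and the set of non-zero entries vary, we see that all the $\Lambda_n$ take values in one semialgebraic set $V$ of real dimension at most $(1-\delta)\lambda^2+b^+-1$.

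Put $N=\lceil((1-\delta)\lambda^2+b^+)/2\rceil$, so that $2N>\dim V$. The complex linear maps to $\mathbb C^N$ that kill a given non-zero vector have real codimension $2N$. Hence a generic such map $\Pi$ has $\ker\Pi\cap V=\{0\}$. For large $\lambda$,
$$N<\lambda^2/2-\operatorname{sign}X/8=\operatorname{ind}\mathfrak s .$$

Lemma 2, applied to $\Pi\Lambda_n$, gives solutions with $r_n>n$ and forms $\omega_n$ at which $\Lambda_n=0$. Pass to a subsequence with $\omega_n\to\omega$ and $\Phi_n(\omega_n)\to f$, and apply Proposition 1. The resulting curve $T$ meets $\overline U_{il}$ whenever $l<\nu_i:=\nu_i(\omega,f)$.

There are at least $\nu_i-1$ such indices $l$. So for each ball with $w(x_i)\ge3\delta$, Lemma 3 gives
$$\|T\|(B_i)\ge(1-\delta)(\sqrt{2\nu_i}-4)\pi\rho_i^2\ge2(1-\delta)^2\lambda\int_{B_i}f-4\pi\rho_i^2 .$$
Multiply by $\lambda^{-1}\inf_{B_i}\varphi w$ and sum over these balls. The function $\varphi w$ oscillates by $O(\delta)$ on each ball. On the remaining balls $w\le4\delta$, and the integral of $f$ over the uncovered set is at most $\sqrt\delta$.

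We obtain (8) with error $C\sqrt\delta+C_\delta/\lambda$, where $C$ depends only on $(X,g)$. Choose $\delta$ and then $\lambda_0$. ∎

### Passing to the limit in the degree

Let $\mathfrak s_k$ be asymptotic to $\omega_0$. Multiplying $\lambda_k$ by factors tending to 1, we may assume $c_1(\mathfrak s_k)^2=4\lambda_k^2$. Proposition 4 then applies with errors $\varepsilon_k\to0$ that do not depend on the maps $\Phi_n$.

Let $(\omega_k,f_k,T_k)$ be triples that it provides. By (3), we can pass to a subsequence such that:

- $\omega_k\to\omega$ and $f_k\to f$;
- $\lambda_k^{-1}w_k\|T_k\|$ converges to a measure $\mathfrak m$ on $X$;
- $T_k/\lambda_k$ converges on $X\setminus Z_\omega$ to a closed $\omega$-positive current $T_\infty$.

On a compact subset of $X\setminus Z_\omega$, the canonical bundles of $\omega_k$ and $\omega$ are isomorphic for large $k$. So $T_\infty$ represents the restriction of $[\omega_0]$. From (3) and (8),
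$$\mathfrak m\ge2wf\,dv,\qquad\mathfrak m(X)\le\omega_0\cdot\omega,\qquad\mathfrak m=w\|T_\infty\|\ \text{ on }X\setminus Z_\omega. \tag{9}$$

**Proof of Theorem D.** Take $\Phi_n(\omega)=|\omega|$. Every subsequential limit has $f=w$, so (9) gives $1\le\mathfrak m(X)\le\omega_0\cdot\omega\le1$. Hence $\omega=\omega_0$ and $\mathfrak m=2|\omega_0|^2dv=\omega_0\wedge\omega_0$. ∎

## 6. Positive currents near a transverse zero set

Let $\omega_0$ vanish transversely. All $\omega\in\Sigma$ near $\omega_0$ then do too, and the constants below are uniform for such $\omega$. Write $\rho=\operatorname{dist}(\cdot,Z_\omega)$ and $N_s=\{\rho<s\}$. On a tube $N_{2s_0}$ of fixed small radius, $w$ is comparable to $\rho$. If $Z_\omega$ is empty, so are the tubes.

**Lemma 5.** *Let $T$ be a closed current on $X\setminus Z_\omega$.*

*(a) Suppose $T$ is $\omega$-positive with finite energy, and put $e(s)=\int_{N_s}w\,d\|T\|$. Then for $s\le s_0$,*
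$$\|T\|(N_s)\le C\,e(s)/s\le C's\,\mathcal E(T).$$
*In particular, $T$ has finite mass.*

*(b) If $T$ has finite mass and represents the restriction of $c\in H^2(X;\mathbb R)$, then $T(\eta)=c\cdot[\eta]$ for every smooth closed 2-form $\eta$ on $X$.*

*(c) If $T$ has finite mass and intersection number $m$ with every linking sphere, then $\partial T=mZ_\omega$ on $X$, with $Z_\omega$ suitably oriented.*

*Proof.* Let $\phi_t$ be multiplication by $t$ in the normal fibres of the tube. Put
$$H\xi=\int_0^1\phi_t^*(\iota_{\rho\partial_\rho}\xi)\,\frac{dt}t .$$
Then $dH+Hd=1-\phi_0^*$ and $H\xi=O(\rho)$. The map $\phi_0^*$ kills 2-forms, because $Z_\omega$ is one-dimensional.

(a) We have $\omega=dH\omega$. Also $\|d\phi_t\|\le1+C\rho$, and transversality gives $w\circ\phi_t\le(1+C\rho)\,t\,w$. Therefore
$$|H\omega|\le\tfrac12(1+C\rho)\rho w .$$
Apply $T$ to $d(\chi(\rho)H\omega)$, where $\chi$ has compact support in $(0,2s_0)$. This gives
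$$\int\chi w\,d\|T\|\le\int\tfrac12(1+C\rho)\rho|\chi'|w\,d\|T\| .$$
An inner cutoff at radius $\epsilon$ contributes at most $Ce(2\epsilon)$, which tends to $0$. Letting $\chi$ approach the indicator function of $(0,s)$, we get $e(s)\le\frac12(1+Cs)s\,e'(s)$ for almost every $s$.

Since $e$ is monotone, integration gives $e(s')\le C(s'/s)^2e(s)$ for $s'\le s$. Thus
$$\|T\|(N_s)\le C\sum_{l\ge0}\frac{e(2^{-l}s)}{2^{-l}s}\le C\frac{e(s)}s\le C's\,\mathcal E(T).$$

(b) Let $\chi_\epsilon(\rho)$ equal $1$ on $N_\epsilon$ and $0$ outside $N_{2\epsilon}$, with $|d\chi_\epsilon|\le C/\epsilon$. The forms $\eta-d(\chi_\epsilon H\eta)$ are cohomologous to $\eta$ and vanish near $Z_\omega$. So $T$ takes the value $c\cdot[\eta]$ on them. They are uniformly bounded and converge to $\eta$ off $Z_\omega$. Apply dominated convergence.

(c) For a 1-form $\zeta$ on $X$ we have $T(d\zeta)=T(d(\chi_\epsilon\zeta))$. Substitute $\zeta=\phi_0^*\zeta+dH\zeta+Hd\zeta$. The second term contributes $-T(d(H\zeta\,d\chi_\epsilon))=0$. The third contributes $O(\|T\|(N_{2\epsilon}))$, which tends to $0$.

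The first term gives the closed form $d\chi_\epsilon\wedge\phi_0^*\zeta$. It is dual to the sum of the linking spheres, weighted by the integrals of $\zeta$ over the corresponding circles. So $T(d\zeta)=m\int_{Z_\omega}\zeta$. ∎

## 7. Proof of Theorem A

For $\omega\in\Sigma$ and $\sigma\in\mathcal H^+$ with $\sigma\cdot\omega=0$, define
$$f_{\omega,\sigma}=\kappa^{-1}\big(w+\langle\sigma,\hat\omega\rangle\big)_+,$$
where $\kappa>0$ is chosen so that $2\int f_{\omega,\sigma}^2=1$. We have $2\int(w+\langle\sigma,\hat\omega\rangle)w=1$ and $|w+\langle\sigma,\hat\omega\rangle|\le|\omega+\sigma|$. Hence
$$1\le\kappa\le\sqrt{1+\|\sigma\|^2},\qquad2\int wf_{\omega,\sigma}\ge\kappa^{-1}. \tag{10}$$
Zero sets have measure zero by (R5). So $f_{\omega,\sigma}\in L^2$ depends continuously on $(\omega,\sigma)$, by dominated convergence.

The next lemma is where $(*)$ enters.

**Lemma 6.** *Let $\omega_0$ vanish transversely and satisfy $(*)$. There is $t_0>0$ with the following property. Suppose*
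$$\omega\in\Sigma,\quad \sigma\in\mathcal H^+,\quad\sigma\cdot\omega=0,\quad\sigma\cdot\omega_0\le0,\quad0<\|\sigma\|\le t_0 .$$
*Then no closed $\omega$-positive current $T$ representing the restriction of $[\omega_0]$ satisfies both $\|T\|\ge2f_{\omega,\sigma}\,dv$ and $\mathcal E(T)\le\omega_0\cdot\omega$.*

*Proof.* Suppose $T$ exists. Put $t=\|\sigma\|$, $\tau=\sigma/t$, $p=\langle\tau,\hat\omega\rangle$ and $f=f_{\omega,\sigma}$. The function $p$ is uniformly bounded.

By (10), $\omega_0\cdot\omega\ge(1+t^2)^{-1/2}$. So for small $t_0$ the form $\omega$ is close to $\omega_0$, and Lemma 5 applies with uniform constants. By $(*)$ and the compactness of $\Sigma$,
$$\int p^2dv\ge C^{-1}\int\langle\tau,\omega\rangle^2dv\ge c>0 .$$

Consider the non-negative measure $\vartheta=\|T\|-2f\,dv$ on $X\setminus Z_\omega$. By (10),
$$\int w\,d\vartheta\le1-(1+t^2)^{-1/2}\le t^2 .$$
Outside $N_{\sqrt t}$ we have $w\ge\sqrt t/C$, so $\vartheta$ has mass $O(t^{3/2})$ there.

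The tube $N_{\sqrt t}$ has volume $O(t^{3/2})$, and $wf=O(t)$ on it. Hence $e(\sqrt t)\le Ct^{5/2}+t^2$, and Lemma 5(a) gives $\|T\|(N_{\sqrt t})=O(t^{3/2})$. So the total mass of $\vartheta$ is $O(t^{3/2})$.

Now $\int pw\,dv=0$. The function $(w+tp)_+$ differs from $w+tp$ by $O(t)$, and only on a set of volume $O(t^3)$. By Lemma 5(b) and (1),
$$0\ \ge\ \omega_0\cdot\tau=T(\tau)=\frac2\kappa\int p\,(w+tp)_+\,dv+\int p\,d\vartheta=\frac{2t}\kappa\int p^2dv+O(t^{3/2}).$$
The right side is positive for small $t$, a contradiction. ∎

**Existence.** Fix $0<t\le t_0$. For $\omega\in\Sigma$ put
$$v(\omega)=(\omega_0\cdot\omega)\,\omega-\omega_0,\qquad\sigma^{(n)}(\omega)=\frac{t\,v(\omega)}{\max(\|v(\omega)\|,1/n)} .$$
Then $v(\omega)\cdot\omega=0$ and $v(\omega)\cdot\omega_0\le0$, and $v$ vanishes only at $\pm\omega_0$.

For each large $k$, apply Proposition 4 to $\mathfrak s_k$ and the continuous maps $\Phi_n(\omega)=f_{\omega,\sigma^{(n)}(\omega)}$. Pass to a further subsequence in $n$ along which $\sigma^{(n)}(\omega_n)$ converges. We obtain a triple $(\omega_k,f_{\omega_k,\sigma_k},T_k)$ with
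$$\sigma_k\cdot\omega_k=0,\qquad\sigma_k\cdot\omega_0\le0,\qquad\|\sigma_k\|\le t .$$
Moreover, $\|\sigma_k\|=t$ unless $\omega_k=\pm\omega_0$.

For large $k$ we cannot have $\omega_k=-\omega_0$, since the right side of (3) would be negative. Suppose $\omega_k\ne\omega_0$ for infinitely many $k$. A subsequential limit along these $k$ has $\|\sigma\|=t$, and by (9) the current $T_\infty$ contradicts Lemma 6.

Hence $\omega_k=\omega_0$ for all large $k$, and $T_k$ is an $(\omega_0,\mathfrak s_k)$-curve. By Lemma 5(a) and (c), it has finite area and boundary $Z$.

**Equidistribution.** The argument above works for each fixed $t\le t_0$. By a diagonal choice we may take $t=t_k\to0$ and still have $\omega_k=\omega_0$. Then $f_k\to|\omega_0|$, and (9) forces $\|T_\infty\|=2|\omega_0|\,dv$ for every subsequential limit.

So $T_\infty$ is given by a bounded 2-form. By (1) this form is $\omega_0+\xi$ with $\xi$ anti-self-dual. Lemma 5(b) gives $\int\xi\wedge\eta=0$ for every smooth closed $\eta$ on $X$. Thus $\xi$ is weakly closed, hence harmonic and smooth. Taking $\eta=\xi$ gives $\xi=0$.

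Therefore $T_k/\lambda_k\to\omega_0$ on $X\setminus Z$. Lemma 5(a) gives $\lambda_k^{-1}\|T_k\|(N_s)\le Cs$, so the convergence holds on $X$.

**Converse.** Let $\eta\in\mathcal H^+$ be pointwise orthogonal to $\omega_0$, and let $c\in H^2(X;\mathbb Z)$. Both $\mathfrak s_k$ and $\mathfrak s_k+c$ are asymptotic to $\omega_0$. The difference of the corresponding curves has finite mass and represents $c$. By (1), $\eta$ vanishes on both curves, so $c\cdot[\eta]=0$ by Lemma 5(b). As $c$ is arbitrary, $\eta=0$. ∎

## 8. The condition (∗)

**Proof of Proposition B.** Consider the metrics $g$ for which $\omega_0$ is self-dual, and put $\mathcal A_g=\{\eta\in\mathcal H_g^+:\eta\wedge\omega_0=0\}$. Condition $(*)$ says that $\mathcal A_g=0$. The spaces $\mathcal H^+_g$ vary smoothly, so $\dim\mathcal A_g$ is upper semicontinuous. This proves openness.

Suppose $\mathcal A_g\ne0$ on a non-empty open set of metrics. Choose $g$ in that set with $\dim\mathcal A_g$ minimal, so that the dimension is constant near $g$. Take $0\ne\eta\in\mathcal A_g$ and a ball $U$ on which neither $\eta$ nor $\omega_0$ vanishes. For a 1-form $a$ compactly supported in $U$, define
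$$m:\Lambda^+\to\Lambda^-,\qquad m(\xi)=|\eta|^{-2}\langle\xi,\eta\rangle\,d^-a .$$
For small $s$, the graphs of $sm$ are the bundles $\Lambda^+$ of a smooth path of metrics $g_s$ with $g_0=g$. Since $m(\omega_0)=0$, the form $\omega_0$ remains self-dual.

By constancy of dimension, $\eta$ extends to a smooth path $\eta_s\in\mathcal A_{g_s}$. Its derivative $\dot\eta$ at $s=0$ is closed, with $\dot\eta^-=d^-a$ and $\dot\eta\wedge\omega_0=0$. So $\dot\eta-da\in\mathcal H_g^+$, and $da\wedge\omega_0$ lies in the finite-dimensional space $\mathcal H_g^+\wedge\omega_0$. But $da\wedge\omega_0=d(a\wedge\omega_0)$ can be any 4-form of integral zero compactly supported in $U$. This is a contradiction. ∎

**Proof of Theorem C.** If $(*)$ holds, apply Theorem A. Otherwise let $0\neq\eta\in\mathcal H^+$ be pointwise orthogonal to $\omega_0$. On $X\setminus Z$ it is a closed $J$-anti-invariant form, hence the real part of a section $\phi$ of $K$. We construct its zero divisor following Bonthrone and Zhang [BZ], and then bound the area.

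The $(2,1)$-part of $d\eta=0$ has the form $\bar\partial\phi+\mathcal N\bar\phi=0$, with $\mathcal N$ a tensor. So $\phi$ satisfies a real-linear Cauchy–Riemann equation along every $J$-holomorphic disc. By the Carleman similarity principle, either it vanishes identically on the disc, or its zeros are isolated and have index equal to their order of vanishing.

Thus the degree of $\phi$ on discs whose boundary avoids $D=\eta^{-1}(0)\setminus Z$ is a positive cohomology assignment for $D$, in the sense of [T, §7c]. By (R5), $D$ has finite 2-dimensional Hausdorff measure. Proposition 7.4 of [T] states that a closed subset of a symplectic 4-manifold with these two properties is a $J$-holomorphic subvariety, with positive multiplicities whose intersection numbers give the assignment. We obtain a $J$-holomorphic cycle $T$ supported on $D$ and dual to $c_1(K)$.

At a smooth point $p$ of $D$, choose a complex line that is transverse to $D$ and on which the leading Taylor term of $\eta$ does not vanish identically. Testing with a small $J$-holomorphic disc tangent to this line shows that the multiplicity of $T$ at $p$ is the vanishing order of $\eta$ at $p$.

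That order is finite and upper semicontinuous on the compact manifold $X$, so it is bounded. Hence $T$ has finite area and is an $\omega_0$-curve. Since $K$ has degree 2 on each linking sphere, Lemma 5(c) gives $\partial T=2Z$. ∎

## References

[ADK] D. Auroux, S. Donaldson, L. Katzarkov, *Singular Lefschetz pencils*, Geom. Topol. 9 (2005).

[Bä] C. Bär, *Zero sets of solutions to semilinear elliptic systems of first order*, Invent. Math. 138 (1999).

[Be] G. Beiner, *The ECH and alternative ECH capacities of closed symplectic 4-manifolds*, arXiv:2608.19042.

[BF] S. Bauer, M. Furuta, *A stable cohomotopy refinement of Seiberg–Witten invariants: I*, Invent. Math. 155 (2004).

[BZ] L. Bonthrone, W. Zhang, *J-holomorphic curves from closed J-anti-invariant forms*, arXiv:1808.09356.

[CHR] D. Cristofaro-Gardiner, M. Hutchings, V. Ramos, *The asymptotics of ECH capacities*, Invent. Math. 199 (2015).

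[D] S. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).

[DSS] C. De Lellis, E. Spadaro, L. Spolaor, *Regularity theory for 2-dimensional almost minimal currents III: blowup*, arXiv:1508.05510.

[G] C. Gerig, *Taming the pseudoholomorphic beasts in $\mathbb R\times(S^1\times S^2)$*, Geom. Topol. 24 (2020); *Seiberg–Witten and Gromov invariants for self-dual harmonic 2-forms*, arXiv:1809.03405.

[H] M. Hutchings, *An elementary alternative to ECH capacities*, Proc. Natl. Acad. Sci. USA 119 (2022).

[I] K. Irie, *Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows*, J. Symplectic Geom. 19 (2021).

[IL] T. Iwaniec, A. Lutoborski, *Integral estimates for null Lagrangians*, Arch. Rational Mech. Anal. 125 (1993).

[Ja] S. Jabuka, *Symplectic surfaces and generic J-holomorphic structures on 4-manifolds*, Illinois J. Math. 48 (2004).

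[Ki] J. King, *The currents defined by analytic varieties*, Acta Math. 127 (1971).

[LL] T.-J. Li, A.-K. Liu, *Family Seiberg–Witten invariants and wall crossing formulas*, arXiv:math/0107211.

[OT] C. Okonek, A. Teleman, *Seiberg–Witten invariants for manifolds with $b_+=1$, and the universal wall crossing formula*, arXiv:alg-geom/9603003.

[PPS] D. Parise, A. Pigati, D. Stern, *Convergence of the self-dual U(1)-Yang–Mills–Higgs energies to the (n−2)-area functional*, arXiv:2103.14615.

[RT] T. Rivière, G. Tian, *The singular set of 1-1 integral currents*, Ann. of Math. 169 (2009).

[Sh] T. Shibata, *Symplectic capacities and Weyl laws from Abelian Higgs min max theory*, arXiv:2610.34062.

[St] W. Stoll, *The growth of the area of a transcendental analytic set I, II*, Math. Ann. 156 (1964).

[T] C. H. Taubes, *Seiberg–Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic 2-forms*, Geom. Topol. 3 (1999), 167–210.

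[TWZ] Q. Tan, H. Wang, J. Zhou, *A note on the deformations of almost complex structures on compact four-manifolds*, arXiv:1411.4103.
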